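\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Az}{\mathbb A}
\newcommand{\Cz}{\mathbb C}
\newcommand{\Fz}{\mathbb F}
\newcommand{\Pz}{\mathbb P}
\newcommand{\Tz}{\mathbb T}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
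\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\hN}{\widehat N}
\newcommand{\oD}{\overline D}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\spkl}[1]{\langle#1\rangle}

\begin{document}

\title[Ring C*-algebras of matrix rings]{Ring C*-algebras of $2\times2$ matrix rings determine global fields and their infinite places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be the ring of integers in a number field or in a global function field. We prove that the ring C*-algebra of the matrix ring $\Mat_2(R)$ determines $R$ up to isomorphism. In fact, the Morita equivalence class of its unique simple quotient already does so, with no Cartan subalgebra, time evolution or state specified. The proof is a deformation/rigidity argument carried out on a C*-algebra without traces.
\end{abstract}

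\maketitle

\tableofcontents

\setlength{\parindent}{0pt} \setlength{\parskip}{0.3cm}

\section{Introduction}

The ring C*-algebra $\fA[R]$ of a ring $R$ is generated by the operators of addition and multiplication on $\ell^2(R)$. It was introduced by Cuntz \cite{Cu} for $R=\Zz$, by Cuntz and Li \cite{CL1} for integral domains with finite quotients, and by Li \cite{Li1} for general rings. For rings coming from number theory, the basic question is how much arithmetic can be read off from this C*-algebra.

If $R$ is the ring of integers in a global field, then $\fA[R]$ is a UCT Kirchberg algebra. The question then becomes one about K-theory, and little turns out to survive. Building on \cite{CL2}, Li and L\"uck \cite{LL} showed that all number fields give the same algebra. For function fields with one infinite place, Li \cite{Li2} extended \cite{CL3} and computed the K-groups after inverting one integer. He also showed that, for a fixed field of constants and under a coprimality assumption, their torsion detects the inertia degree at infinity. The curve itself is lost. For instance, by \cite[Theorem~1.1]{Li2} and the Kirchberg--Phillips theorem, all smooth projective curves over $\Fz_q$ with one rational point removed give Morita equivalent algebras.

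We show that nothing is lost if the same construction is applied to the ring $\Mat_2(R)$. In a function field we allow any finite non-empty set of places as the set of infinite places. The C*-algebra $\fA[\Mat_n(R)]$ has a unique simple quotient, which we denote by $\fB[\Mat_n(R)]$. It is the reduced C*-algebra of the purely infinite groupoid studied by Bruce and Li \cite{BL1}. Our main result is the following.

\begin{theorem}
\label{main1}
Let $R_K$ and $R_L$ be the rings of integers in global fields $K$ and $L$, and let $n\geq1$. The following are equivalent:
\begin{itemize}
\item[(a)] $\fA[\Mat_n(R_K)]$ and $\fA[\Mat_2(R_L)]$ are Morita equivalent;
\item[(b)] $\fB[\Mat_n(R_K)]$ and $\fB[\Mat_2(R_L)]$ are Morita equivalent;
\item[(c)] $n=2$, and the rings $R_K$ and $R_L$ are isomorphic.
\end{itemize}
\end{theorem}

Thus a number field is determined by a simple C*-algebra. For a function field, the C*-algebra determines the field together with its set of infinite places. In particular it separates isogenous elliptic curves whenever their function fields are not isomorphic.

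The first half of the proof uses very little about the second algebra, and it gives our second result.

\begin{theorem}
\label{main2}
Let $K$ and $L$ be global fields and let $n\geq2$. Suppose that $\fB[\Mat_n(R_K)]$ is Morita equivalent to $D\rtimes_r\GL_2(L)$ for some action of the discrete group $\GL_2(L)$ on a separable nuclear C*-algebra $D$. Then $n=2$, and $K$ embeds into $L$.
\end{theorem}

The closest earlier result is due to Bruce and Li \cite{BL2}. For number fields and all $n$, they show that the groupoid of $\Mat_n(R_K)$ determines $n$ and $K$. This amounts to assuming that the isomorphism of C*-algebras preserves the canonical Cartan subalgebras. By \cite{LL} that assumption cannot be dropped for $n=1$, and Theorem~\ref{main1} removes it for $n=2$. Number fields have also been recovered from C*-algebras without extra structure, by Kubota and Takeishi \cite{KT} for Bost--Connes algebras and by Bruce and Takeishi \cite{BrT} for the crossed product of the finite adeles by the multiplicative group. Those algebras are far from simple, and the proofs rest on their ideal structure.

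Our method comes from Popa's deformation/rigidity theory. As in \cite{Po}, we play relative property (T) against the Haagerup property; see also \cite{Su} for C*-algebras with a trace. On the rigid side we use an argument of Burger \cite{Bu}, in forms close to those of Shalom \cite{Sh}, Ioana \cite{Io} and Ioana--Shalom \cite{IS}. The deformation is the one by which Guentner, Higson and Weinberger \cite{GHW} prove the Haagerup property for $\GL_2$ over a field.

The difficulty is that our algebras have no trace. An isomorphism need not respect any given state, so it does not obviously extend to any von Neumann algebras, and Popa's compactness argument is not available. We replace it by two observations. The first is that the rigid subalgebra lies in the centralizer of only one state, which forces certain representations to be normal. The second is that, as a consequence, intertwiners for the deformation can be multiplied. As in \cite{CHH}, passing to a tensor power then leads from a representation close to the trivial one to the regular representation.

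Section~\ref{pre} describes the C*-algebras and their canonical state. Section~\ref{rigid} contains the rigidity statements, and Section~\ref{deform} the deformation. In Section~\ref{group} we construct a homomorphism between the multiplicative groups and deduce Theorem~\ref{main2}, which settles the case of number fields. Function fields can embed into each other without being isomorphic, so they require a second deformation. We use it to show that the embedding is onto (Section~\ref{onto}) and that it matches the infinite places (Section~\ref{places}).

\section{Preliminaries}
\label{pre}

\subsection{Ring C*-algebras of matrix rings}

Let $K$ be a global field and $S$ its set of infinite places. So $S$ consists of the archimedean places if $K$ is a number field, and $S$ is a given finite non-empty set of places if $K$ is a function field. All other places are called finite. For a non-archimedean place $w$, let $O_w$ be the valuation ring of $K_w$. The ring of integers $R=R_K$ consists of the elements of $K$ lying in $O_w$ for all $w\notin S$. It is a finitely generated ring. In positive characteristic this includes the integral closures of $\Fz_p[T]$ considered in \cite{Li2}. By strong approximation, $K$ is dense in the ring $\Az_f$ of finite adeles. We refer to \cite{We} for adeles and to \cite{Ta} for von Neumann algebras.

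The ring C*-algebra $\fA[\Mat_n(R)]$ is the C*-algebra on $\ell^2(\Mat_n(R))$ generated by the operators
\[
 U^b\delta_r=\delta_{b+r},\qquad S_a\delta_r=\delta_{ar}\qquad(a,b\in\Mat_n(R),\ \det a\neq0).
\]
Put $V=\Mat_n(K)$, $X=\Mat_n(\Az_f)$ and $G=\GL_n(K)$. The additive group $V$ acts on $X$ by translation, and $G$ acts by left multiplication. We set
\[
 B=C_0(X)\rtimes V,\qquad A=B\rtimes_rG,\qquad M=L^\infty(X)\rtimes(V\rtimes G),
\]
where $X$ carries Haar measure. Then $A$ is weakly dense in $M$. We write $v^b$ and $t_g$ for the canonical unitaries attached to $b\in V$ and $g\in G$, and $E\colon M\to L^\infty(X)$ for the canonical conditional expectation.

Let $\Omega=\prod_{w\notin S}\Omega_w$ be a compact open subgroup of $X$, and let $e\in C_0(X)$ be its characteristic function. Unless we say otherwise, $\Omega$ is the \emph{standard} subgroup, given by $\Omega_w=\Mat_n(O_w)$. The following lemma is essentially known, see \cite{BL1}.

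\begin{lemma}
\label{quotient}
$\fA[\Mat_n(R)]$ has a largest proper ideal, and the quotient $\fB[\Mat_n(R)]$ by this ideal is isomorphic to $eAe$. Moreover, $A\cong eAe\otimes\cK$.
\end{lemma}

\begin{proof}
Let $A_{\max}$ be the full crossed product of $C_0(X)$ by $V\rtimes G$. If $b$ and $c$ run through representatives of $V/\Mat_n(R)=X/\Omega$, then the elements $v^bev^{-c}$ are matrix units whose diagonal sums strictly to $1$. So $e$ is full in $A_{\max}$, and $A\cong eAe\otimes\cK$.

The orbit $V\subseteq X$ gives a representation of $A_{\max}$ on $\ell^2(V)$, in which $v^be$ and $t_ae$ act as $U^b$ and $S_a$. For $0\neq m\in R$ and $c\in\Mat_n(R)$, the characteristic function of $c+m\Omega$ acts as $U^cS_mS_m^*U^{-c}$. If $mb$ and $mg$ are integral, then $ev^bt_ge$ acts as $S_m^*U^{mb}S_{mg}$. Hence $\fA[\Mat_n(R)]$ is the image of $eA_{\max}e$.

The action of $V\rtimes G$ on $X$ is minimal and topologically free. By minimality, a proper ideal of $A_{\max}$ meets $C_0(X)$ trivially. By \cite[Theorem~1]{AS} it is then contained in the kernel of $A_{\max}\to A$. The lemma follows.
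\end{proof}

\subsection{The canonical state}

From now on, $n\geq2$. Let $\mu$ be the Haar probability measure on $\Omega$, and define a normal state on $M$ by
\[
 \varphi(a)=\int_\Omega E(a)\,d\mu .
\]
Its support is $e$. For a subgroup $\Gamma\subseteq\SL_n(K)$ put
\[
 A_\Gamma=e(B\rtimes_r\Gamma)e .
\]
As $V\rtimes\SL_n(K)$ preserves Haar measure, $A_\Gamma$ lies in the centralizer of $\varphi$. We regard $C(\Omega_w)\subseteq C(\Omega)$ as subalgebras of $eAe$. All of this makes sense for arbitrary $\Omega$.

\begin{lemma}
\label{diagonal}
Let $\Omega$ be arbitrary and let $w$ be a finite place. Let $\psi$ be a state on $eAe$ with $C(\Omega_w)$ in its centralizer, and let $\nu$ be the measure on $\Omega$ defined by $\psi$. If the image of $\nu$ in $\Omega_w$ is absolutely continuous, then $\psi(a)=\int E(a)\,d\nu$ for all $a\in eAe$.
\end{lemma}

\begin{proof}
We have to show that $\psi(a)=0$ for $a=efv^bt_ge$ with $f\in C_0(X)$ and $(b,g)\neq(0,1)$. The fixed points of $x\mapsto gx+b$ in $\Omega_w$ form a closed null set. Given $\varepsilon>0$, we can therefore partition $\Omega_w$ into clopen sets $C_0,\dotsc,C_r$ such that $\psi(1_{C_0})<\varepsilon$ and $(gC_i+b)\cap C_i=\emptyset$ for $i\geq1$. Then $\psi(a)=\sum_i\psi(1_{C_i}a1_{C_i})=\psi(1_{C_0}a1_{C_0})$ has modulus at most $\varepsilon\norm a$.
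\end{proof}

Let $\Sigma$ be a finite non-empty set of finite places. Write $\Omega=\Omega_\Sigma\times\Omega^\Sigma$, where $\Omega_\Sigma=\prod_{w\in\Sigma}\Omega_w$. For a subring $R_0\subseteq R$, the set
\[
 W(\Sigma,R_0)=\{\zeta\chi v^be:\ \zeta\in\Tz,\ \chi\text{ a character of }\Omega_\Sigma,\ b\in\Mat_n(R_0)\}
\]
is a group of unitaries in $eBe$. We put
\[
 W_\Sigma=W(\Sigma,R),\qquad B_\Sigma=C_0(X/\Omega^\Sigma)\rtimes V\subseteq B .
\]
The algebra $B_\Sigma$ contains the matrix units $v^bev^{-c}$, and $eB_\Sigma e=C^*(W_\Sigma)$. It is normalized by $t_g$ for $g$ in
\[
 G_\Sigma=\{g\in G:\ g\in\GL_n(O_w)\text{ for all }w\notin S\cup\Sigma\}.
\]
The union of the $B_\Sigma$ is dense in $B$, and the union of the $G_\Sigma$ is $G$.

\begin{corollary}
\label{unique}
The only state on $eAe$ which is invariant under conjugation by $W_\Sigma$ is $\varphi$. Moreover, $B_\Sigma'\cap M=\Cz1$. In particular, $M$ is a factor.
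\end{corollary}

\begin{proof}
An invariant state has $C(\Omega_\Sigma)$ in its centralizer. Its measure on $\Omega$ is invariant under the dense subgroup $\Mat_n(R)$, so it is $\mu$. Now apply Lemma~\ref{diagonal}.

Let $f\in eMe$ be a projection commuting with $W_\Sigma$. The normal functional $\varphi(f\cdot f)$ is $W_\Sigma$-invariant, so it equals $\varphi(f)\varphi$. Evaluating at $e-f$ gives $f\in\{0,e\}$. Using the matrix units, we conclude that $B_\Sigma'\cap M=\Cz1$.
\end{proof}

For $\Delta\subseteq\SL_n(R)$, the unitaries $t_ge$, $g\in\Delta$, generate a copy of the group von Neumann algebra $L(\Delta)$ in the centralizer of $\varphi$. Hence there is a conditional expectation $eMe\to L(\Delta)$. The group $\SL_n(R)$ contains $\SL_2(\Zz)$ or $\SL_2(\Fz_p[T])$, so it is not amenable. It follows that $M$ is not injective and that $A$ is not nuclear.

\section{Rigidity of the additive part}
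\label{rigid}

By a \emph{bimodule} we mean a Hilbert space with a non-degenerate representation of $A$ and a commuting normal right action of $M$. The left action is not assumed to extend to $M$. Let $\Gamma\subseteq\SL_n(K)$ be a subgroup. We call a sequence of unit vectors $\xi_k$ in bimodules $\cH_k$ \emph{$\Gamma$-central} if
\[
 \norm{e\xi_ke-\xi_k}\to0\qquad\text{and}\qquad\norm{a\xi_k-\xi_ka}\to0\quad\text{for all }a\in A_\Gamma .
\]
After a small perturbation we may always assume that $\xi_k=e\xi_ke$. The main result of this section says that such a sequence is uniformly central on the groups $W(\Sigma,R_0)$.

\begin{proposition}
\label{uniform}
Let $R_0\subseteq R_1$ be subrings of $K$. Assume that $R_0$ is finitely generated and contained in $R$, and that $R_1\not\subseteq O_w$ for every $w\in\Sigma$. Then every $\SL_n(R_1)$-central sequence satisfies
\[
 \sup_{a\in W(\Sigma,R_0)}\norm{a\xi_k-\xi_ka}\to0 .
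\]
\end{proposition}

We first treat the functions at one place.

\begin{lemma}
\label{oneplace}
Let $\Omega$ be arbitrary, let $w$ be a finite place, and let $R_1\not\subseteq O_w$ be a subring of $K$. For every $\SL_n(R_1)$-central sequence $(\xi_k)$ there are unit vectors $\eta_k=e\eta_ke$, defined for large $k$, which commute with $C(\Omega_w)$ and satisfy $\norm{\xi_k-\eta_k}\to0$.
\end{lemma}

\begin{proof}
The left and right actions of $C(\Omega)$ on $e\cH_ke$ define a spectral measure $P_k$ on $\Omega\times\Omega$. Put $\nu_k=\spkl{P_k(\cdot)\xi_k,\xi_k}$, and let $m_k$ be the image of $\nu_k$ under
\[
 d\colon\Omega\times\Omega\to\Mat_n(K_w),\qquad d(x,x')=x_w-x'_w .
\]
The vector $P_k(d^{-1}(0))\xi_k$ commutes with $C(\Omega_w)$. So it suffices to prove that $m_k(\{0\})\to1$.

Fix $g\in\SL_n(R_1)$, and let $C_1,\dotsc,C_r$ be the cosets of $\Omega\cap g^{-1}\Omega$ in $\Omega$. Since $g$ preserves Haar measure, $g\Omega\cap\Omega$ also has index $r$ in $\Omega$. Since $V$ is dense in $X$, there are $b_i\in V$ such that the sets $gC_i+b_i$ partition $\Omega$. Then $u=\sum_iv^{b_i}t_g1_{C_i}$ is a unitary in $A_{\SL_n(R_1)}$. It implements the homeomorphism $\tilde g$ of $\Omega$ given on $C_i$ by $x\mapsto gx+b_i$. From $\norm{u\xi_ku^*-\xi_k}\to0$ we get $\norm{(\tilde g\times\tilde g)_*\nu_k-\nu_k}\to0$. The $1_{C_i}$ asymptotically commute with $\xi_k$, so $\nu_k(\bigcup_iC_i\times C_i)\to1$. On this set we have $d\circ(\tilde g\times\tilde g)=g\cdot d$. Therefore
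\[
 \norm{g_*m_k-m_k}\to0\qquad\text{for all }g\in\SL_n(R_1).
\]

Suppose that $m_k(\{0\})$ does not tend to $1$. Pass to a subsequence along which it stays away from $1$, restrict $m_k$ to the non-zero matrices, and normalize. Then push these measures forward by the equivariant map sending a matrix to the line spanned by its first non-zero column. A weak* cluster point is an $\SL_n(R_1)$-invariant probability measure on $\Pz^{n-1}(K_w)$.

There is no such measure. Indeed, choose $c\in R_1\setminus O_w$ and $i\neq l$. As $r\to\infty$, the elementary matrices $e_{il}(c^r)$ move every point with $x_l\neq0$ towards the $i$-th coordinate line, which lies in the hyperplane $x_l=0$. By dominated convergence, an invariant measure is supported on this hyperplane. This cannot hold for all $l$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{uniform}]
Every element of $W(\Sigma,R_0)$ is a product of one unitary from each $C(\Omega_w)$, $w\in\Sigma$, and one element $v^be$. By Lemma~\ref{oneplace}, only the last factor remains to be treated.

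The group $\Mat_n(R_0)\rtimes\SL_n(R_0)$ acts unitarily on $e\cH_ke$ by conjugation, and the $\xi_k$ are asymptotically invariant. For every finitely generated commutative ring $R_0$, the pair $(R_0^2\rtimes\SL_2(R_0),R_0^2)$ has relative property (T) \cite[\S3]{Sh}. Since $R_0^2$ is normal, this implies that asymptotically invariant vectors are asymptotically close to $R_0^2$-invariant ones. We apply this to the copies of $R_0^2$ in $\Mat_n(R_0)$ given by two entries of one column. There are finitely many of them, and their sum is $\Mat_n(R_0)$. Hence $\norm{v^b\xi_kv^{-b}-\xi_k}\to0$ uniformly in $b\in\Mat_n(R_0)$.
\end{proof}

In Section~\ref{onto} we need a variant for groups which are bounded at all places but one. If $K$ is a function field and $w_1,\dotsc,w_r$ are places, let $\cO(w_1,\dotsc,w_r)$ be the ring of elements of $K$ without poles elsewhere. Fix a finite place $w$. The group $V_0=\Mat_n(\cO(w))$ is discrete and cocompact in $\Mat_n(K_w)$. As these are vector spaces over a finite field, $V_0$ has a complement $\Omega_w$ which is a compact open subgroup. We say that $\Omega$ is \emph{adapted to $w$} if $\Omega_w$ is such a complement and all other factors are standard.

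\begin{lemma}
\label{stable}
Let $K$ be a function field, let $n=2$, and let $\Omega$ be adapted to $w$. For every $\SL_2(\cO(w))$-central sequence $(\xi_k)$, the states $\psi_k(a)=\spkl{a\xi_k,\xi_k}$ on $A$ converge to $\varphi$ in norm.
\end{lemma}

\begin{proof}
Put $\Gamma=\SL_2(\cO(w))$. By Lemma~\ref{oneplace} we may assume that $\xi_k=e\xi_ke$ commutes with $C(\Omega_w)$. Let $\nu_k$ be the measure on $\Omega$ defined by $\psi_k$. Its image in $\Omega_w$ can be computed from the right action, which is normal, so this image is absolutely continuous. By Lemma~\ref{diagonal} it suffices to show that $\norm{\nu_k-\mu}\to0$.

The $\Gamma$-invariant group $\Mat_2(K_w)\times\Omega^{\{w\}}$ is the direct sum of $V_0$ and $\Omega$. Identifying $\Omega$ with the quotient by $V_0$, we obtain an action of $\Gamma$ on $\Omega$ by group automorphisms. Each $g\in\Gamma$ acts as $x\mapsto gx+b(x)$ with $b(x)\in V_0$ locally constant, so it is implemented by a unitary in $A_\Gamma$. Hence $\norm{g_*\nu_k-\nu_k}\to0$.

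This action has spectral gap. Indeed, let $\Az$ be the full adele ring. By strong approximation, $\Omega$ is an equivariant quotient of $\Mat_2(\Az)/\Mat_2(K)$. So its dual embeds into $\Mat_2(K)$, on which $g$ acts by left multiplication with its inverse transpose. The stabilizer of a non-zero matrix fixes a non-zero vector and is therefore abelian. Thus $L^2(\Omega)\ominus\Cz1$ is weakly contained in the regular representation of the non-amenable group $\Gamma$.

Let $J$ run through the subgroups of $\Omega^{\{w\}}$ defined by finitely many congruences $x\equiv0$. They are $\Gamma$-invariant. Let $\mu_J$ be the Haar probability measure on $J$. Since $\Omega/J$ is the product of $\Omega_w$ and a finite group, $\nu_k*\mu_J$ has a density $f_{k,J}$, and
\[
 \norm{g\cdot f_{k,J}^{1/2}-f_{k,J}^{1/2}}_2^2\leq\norm{g\cdot f_{k,J}-f_{k,J}}_1\leq\norm{g_*\nu_k-\nu_k}.
\]
By spectral gap, $\norm{f_{k,J}^{1/2}-1}_2\to0$ uniformly in $J$. Hence $\sup_J\norm{\nu_k*\mu_J-\mu}\to0$. As $J$ shrinks, $\nu_k*\mu_J$ tends to $\nu_k$ in the weak* topology. So $\norm{\nu_k-\mu}\to0$.
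\end{proof}

\section{Deforming along the multiplicative group}
\label{deform}

Let $L$ be a global field and $H=\GL_2(L)$. From now on we assume that $A$ has a second decomposition
\begin{equation}
\label{second}
 A=D\rtimes_{\beta,r}H
\end{equation}
with $D$ separable and nuclear. Let $u_h$, $h\in H$, be the corresponding unitaries. They are multipliers of $A$, so they lie in $M$. We do not assume any relation between \eqref{second} and the state $\varphi$.

Let $\xi_\varphi\in L^2(M)$ be the positive vector representing $\varphi$. For a unitary representation $\rho$ of $H$ on a separable Hilbert space $\cV_\rho$, Fell's absorption principle gives a representation
\[
 \pi_\rho\colon A\to M\mathbin{\bar\otimes}\cL(\cV_\rho),\qquad\pi_\rho(du_h)=du_h\otimes\rho(h)\qquad(d\in D,\ h\in H).
\]
Together with the right action on the first factor, it makes $\cH_\rho=L^2(M)\otimes\cV_\rho$ a bimodule. Fix a finite non-empty set $\Sigma$ of finite places of $K$. We call $\rho$ \emph{admissible} if there is an isometry $x\colon L^2(M)\to\cH_\rho$ which commutes with the right action of $M$ and satisfies
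\begin{equation}
\label{intertwine}
 \pi_\rho(b)x=xb\qquad\text{for all }b\in B_\Sigma .
\end{equation}
With respect to a basis of $\cV_\rho$, such an $x$ is a column with entries in $M$. Our goal in this section is the following.

\begin{proposition}
\label{regular}
The left regular representation $\lambda$ of $H$ is admissible, for every choice of $\Sigma$.
\end{proposition}

\begin{lemma}
\label{normal}
The representation $\rho$ is admissible if and only if $e\cH_\rho e$ contains a non-zero vector commuting with $W_\Sigma$. If $x$ is as in \eqref{intertwine}, then there is a central projection $z_\rho\in\pi_\rho(A)''$ such that $z_\rho x=x$ and such that $a\mapsto\pi_\rho(a)z_\rho$ extends to an isomorphism $M\to\pi_\rho(A)''z_\rho$.
\end{lemma}

\begin{proof}
Let $\eta\in e\cH_\rho e$ be a unit vector commuting with $W_\Sigma$. The normal state $a\mapsto\spkl{\eta a,\eta}$ is supported under $e$ and is $W_\Sigma$-invariant. By Corollary~\ref{unique} it equals $\varphi$. So $x_0(\xi_\varphi a)=\eta a$ defines an isometry $eL^2(M)\to e\cH_\rho$ of right modules, and it intertwines $W_\Sigma$. Summing over representatives of $V/\Mat_n(R)$, we obtain an isometry $x=\sum_b\pi_\rho(v^b)x_0ev^{-b}$ which satisfies \eqref{intertwine}.

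Conversely, given $x$, the vector $\eta=x\xi_\varphi$ lies in $e\cH_\rho e$ and commutes with $W_\Sigma$. Again by Corollary~\ref{unique}, $\spkl{\pi_\rho(a)\eta,\eta}=\varphi(a)$ for $a\in A$. So the cyclic subrepresentation generated by $\eta$ extends to a normal representation of $M$, which is faithful because $M$ is a factor. Let $z_\rho$ be the central support of this subrepresentation. It fixes $\eta$ and commutes with both actions. Since the vectors $\pi_\rho(v^b)\eta a$ with $b\in V$ and $a\in M$ span a dense subspace of the range of $x$, we get $z_\rho x=x$.
\end{proof}

\begin{lemma}
\label{tensor}
If $\rho$ and $\rho'$ are admissible, then so is $\rho\otimes\rho'$.
\end{lemma}

\begin{proof}
Let $x$ and $x'$ be the corresponding isometries, and let $\kappa\colon M\to\pi_\rho(A)''z_\rho$ be the isomorphism from Lemma~\ref{normal}. As $\kappa$ is normal, we may apply it entrywise to infinite matrices over $M$. Then $\kappa(x')\colon\cH_\rho\to\cH_\rho\otimes\cV_{\rho'}$ is a partial isometry with initial projection $z_\rho$. Checking on the elements $du_h$, we see that $\kappa(\pi_{\rho'}(a))=\pi_{\rho\otimes\rho'}(a)(z_\rho\otimes1)$ for all $a\in A$. Hence $\kappa(x')x$ is an isometry of right modules, and for $b\in B_\Sigma$ we have
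\[
 \pi_{\rho\otimes\rho'}(b)\kappa(x')x=\kappa(\pi_{\rho'}(b)x')x=\kappa(x')\pi_\rho(b)x=\kappa(x')xb .\qedhere
\]
\end{proof}

\begin{lemma}
\label{height}
There are unitary representations $\rho_s$ of $H$, for $s>0$, with unit vectors $\zeta_s$ such that $\norm{\rho_s(h)\zeta_s-\zeta_s}\to0$ as $s\to0$ for every $h\in H$, and such that each $\rho_s$ has a tensor power which is contained in a multiple of $\lambda$.
\end{lemma}

\begin{proof}
For a place $\fp$ of $L$, let $\abs{\cdot}_\fp$ be the normalized absolute value. Let $\norm h_\fp$ be the largest absolute value of an entry of $h$ if $\fp$ is non-archimedean, the operator norm if $\fp$ is real, and its square if $\fp$ is complex. Put
\[
 \ell(h)=\sum_\fp\Bigl(\log\frac{\norm h_\fp^2}{\abs{\det h}_\fp}+\bigl\lvert\log\abs{\det h}_\fp\bigr\rvert\Bigr).
\]
For each $h$, only finitely many terms are non-zero. The first term at $\fp$ is a positive multiple of the displacement of a base point in the Bruhat--Tits tree, the hyperbolic plane or hyperbolic $3$-space. The second is the displacement for an action on the real line by translations. The metrics of all these spaces are conditionally of negative type (see \cite{FH} and \cite[Chapter~2]{BHV}). So $\ell$ is symmetric and subadditive, and $\exp(-s\ell)$ is positive definite by Schoenberg's theorem. Let $(\rho_s,\zeta_s)$ be its GNS representation. The first assertion is then clear.

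For every entry $c$ of $h$ we have $\ell(h)\geq2\sum_\fp\max(0,\log\abs c_\fp)$. The sum on the right is the logarithmic height of $c$, and the number of elements of $L$ of logarithmic height at most $r$ grows at most exponentially in $r$. Hence, given $s$, the function $\exp(-ms\ell)$ lies in $\ell^2(H)$ for some positive integer $m$. The vectors $\rho_s(h_1)\zeta_s\otimes\dots\otimes\rho_s(h_m)\zeta_s$ are total for $\rho_s^{\otimes m}$. The positive definite function of such a vector is
\[
 h\mapsto\prod_i\exp(-s\ell(h_i^{-1}hh_i))\leq\mathrm{const}\cdot\exp(-ms\ell(h)).
\]
It is square summable, so it is a coefficient of $\lambda$ by \cite[13.8.6]{Di}. This proves the second assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{regular}]
Put $\xi_s=\xi_\varphi\otimes\zeta_s\in\cH_{\rho_s}$. As $s\to0$, we have $\norm{\pi_{\rho_s}(a)\xi_s-a\xi_\varphi\otimes\zeta_s}\to0$ for $a=du_h$, and hence for all $a\in A$ by norm density. Since $A_{\SL_n(K)}$ commutes with $\xi_\varphi$, the sequence $(\xi_{1/k})$ is $\SL_n(K)$-central. Apply Proposition~\ref{uniform} with $R_0=R$ and $R_1=K$. For some $s$ we obtain $\norm{a\xi_sa^*-\xi_s}\leq\frac12$ for all $a\in W_\Sigma$. The element of least norm in the closed convex hull of the vectors $a\xi_sa^*$ is non-zero, lies in $e\cH_{\rho_s}e$ and commutes with $W_\Sigma$. So $\rho_s$ is admissible. By Lemmas~\ref{tensor} and \ref{height}, a multiple of $\lambda$ is admissible. Some component of the corresponding vector in Lemma~\ref{normal} is non-zero, so $\lambda$ is admissible.
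\end{proof}

\section{Recovering the multiplicative group}
\label{group}

Let $\oD$ be the weak closure of $D$ in $M$. It is injective, and $\beta_h=\Ad u_h$ extends to it. Put
\[
 \hN=\oD\mathbin{\bar\otimes}\cL(\ell^2(H)),
\]
which is again injective. Let $\epsilon_h$ be the projection onto $\Cz\delta_h\subseteq\ell^2(H)$, which we also regard as an element of $\hN$. The regular representation $j\colon A\to\hN$ is given by
\[
 j(d)=\sum_{h\in H}\beta_h^{-1}(d)\otimes\epsilon_h,\qquad j(u_h)=1\otimes\lambda(h).
\]
It generates the von Neumann crossed product $N=\oD\rtimes H$. Let $\gamma_h$ be the tensor product of $\beta_h$ with conjugation by the unitary $\delta_k\mapsto\delta_{kh^{-1}}$. Then $\gamma$ is an action of $H$ on $\hN$ with fixed point algebra $N$ \cite[\S X.1]{Ta}. The $\epsilon_k$ commute with $j(D)$, and
\begin{equation}
\label{relations}
 j(u_h)\epsilon_k=\epsilon_{hk}j(u_h),\qquad\gamma_h(\epsilon_k)=\epsilon_{kh^{-1}} .
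\end{equation}

The unitary $\sum_hu_h^*\otimes\epsilon_h$ conjugates $\pi_\lambda$ into $j$. By Proposition~\ref{regular} and Lemma~\ref{normal}, there is a central projection $z\in N$ such that $a\mapsto j(a)z$ extends to an isomorphism $M\to Nz$. As $M$ is a factor, there is only one such projection, so $z$ does not depend on $\Sigma$. \emph{We identify $M$ with $Nz\subseteq z\hN z$.} The result of this section is the following.

\begin{proposition}
\label{projection}
There are a finite central subgroup $Z\subseteq H$, a projection $p\in z\hN z$ and a homomorphism $\vartheta\colon G\to H/Z$ with these properties:
\begin{itemize}
\item[(i)] $p$ commutes with $B$, is fixed by $Z$, and $\sum_{h\in H/Z}\gamma_h(p)=z$;
\item[(ii)] $t_gpt_g^*=\gamma_{\vartheta(g)}^{-1}(p)$ for all $g\in G$;
\item[(iii)] $\ker\vartheta\cap\SL_n(R)$ is amenable.
\end{itemize}
\end{proposition}

\begin{proof}
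Fix $\Sigma$ and put $\cP_\Sigma=B_\Sigma'\cap z\hN z$. The action $\gamma$ preserves $\cP_\Sigma$. It is ergodic there, since its fixed point algebra is $B_\Sigma'\cap M=\Cz z$. Call a positive element $c\in\cP_\Sigma$ \emph{integrable} if $\sum_h\gamma_h(c)$ is bounded. This sum then equals $\tau(c)z$ for a scalar $\tau(c)$.

\emph{Step 1. There is a non-zero integrable element.} Let $x=(x_h)_{h\in H}$ be an isometry as in \eqref{intertwine} for $\rho=\lambda$. Thus $x_h\in M$ and $\sum_hx_h^*x_h=z$. For every bounded column $x'=(x'_h)$ over $M$, the sum $\iota(x')=\sum_h\epsilon_hx'_h$ converges strongly in $\hN$. The map $\iota$ is contractive and right $M$-linear. By \eqref{relations}, we have $\iota(\pi_\lambda(a)x')=j(a)\iota(x')$ for $a=du_h$, and hence for all $a\in A$. Therefore $\iota(x)$ commutes with $j(B_\Sigma)$, and
\[
 c=\iota(x)^*\iota(x)=\sum_hx_h^*\epsilon_hx_h
\]
lies in $\cP_\Sigma$. By \eqref{relations} again, $\sum_k\gamma_k(c)=\sum_hx_h^*x_h=z$.

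\emph{Step 2. $\cP_\Sigma$ is induced from a matrix algebra with an ergodic action of a finite subgroup.} By Step~1, some non-zero spectral projection of $c$ is integrable. Every non-zero integrable projection $f$ satisfies $\tau(f)\geq1$, because $f\leq\tau(f)z$. As $\tau$ is additive, $\cP_\Sigma$ contains an integrable minimal projection $f$. Let $p$ be its central support, so that $\cP_\Sigma p=\cL(\cV)$ for a Hilbert space $\cV$. Let $Z\subseteq H$ be the stabilizer of $p$. By ergodicity, $\sum_{h\in H/Z}\gamma_h(p)=z$, and $Z$ acts on $\cL(\cV)$ through an irreducible projective representation $\varpi$. Moreover,
\begin{equation}
\label{frame}
 \sum_{h\in Z}\gamma_h(f)=\tau(f)p .
\end{equation}
Let $\zeta$ be a unit vector in the range of $f$. By \eqref{frame}, the map $\zeta'\mapsto(\spkl{\zeta',\varpi(h)\zeta})_{h\in Z}$ embeds $\varpi$ into a twisted regular representation of $Z$. The latter generates a finite von Neumann algebra. Hence $\cL(\cV)$ is finite, that is, $\dim\cV<\infty$. Taking traces in \eqref{frame} shows that $Z$ is finite.

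\emph{Step 3. $Z$ is central and $\cP_\Sigma\cong\ell^\infty(H/Z)$.} For $g\in G_\Sigma$, conjugation by $t_g$ preserves $\cP_\Sigma$ and commutes with $\gamma$. So it permutes the minimal central projections by an equivariant bijection of $H/Z$. This defines a homomorphism $\vartheta\colon G_\Sigma\to N_H(Z)/Z$ satisfying the formula in (ii). Consider the normal completely positive map
\begin{equation}
\label{Theta}
 \Theta\colon\hN\to M,\qquad\Theta(c)=\frac1{\abs Z}\sum_{h\in H}\gamma_h(pcp).
\end{equation}
It is unital and fixes every element of $M$ which commutes with $p$. In particular it fixes $L(\Delta)\subseteq eMe$, where $\Delta=\ker\vartheta\cap\SL_n(R)$. Composing $e\Theta(\cdot)e$ with the expectation $eMe\to L(\Delta)$, we obtain a completely positive contractive projection from the injective algebra $\hN$ onto $L(\Delta)$. Hence $\Delta$ is amenable.

Suppose that $Z$ contains a non-scalar matrix. The centralizer of a non-scalar $2\times2$ matrix is abelian, and the centralizer of $Z$ has finite index in $N_H(Z)$. So $N_H(Z)$ is amenable, and then so is $\SL_n(R)$, which is false. Thus $Z$ is a finite group of scalars, and so it is cyclic. Irreducible projective representations of cyclic groups are one-dimensional. Hence $\dim\cV=1$.

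\emph{Step 4. Varying $\Sigma$.} The group $Z=Z_\Sigma$ is the kernel of the action of $H$ on $\cP_\Sigma$. As $\Sigma$ grows, $\cP_\Sigma$ decreases and $Z_\Sigma$ increases. Since $L$ has only finitely many roots of unity, there is $\Sigma_0$ such that $Z_\Sigma=Z_{\Sigma_0}$ for all $\Sigma\supseteq\Sigma_0$. For these $\Sigma$, the inclusion $\cP_\Sigma\subseteq\cP_{\Sigma_0}$ is dual to an equivariant self-map of $H/Z_{\Sigma_0}$, so it is an equality. Therefore $\cP_{\Sigma_0}$ commutes with $B$ and is normalized by all $t_g$, $g\in G$. Any minimal projection $p\in\cP_{\Sigma_0}$ has the required properties.
\end{proof}

We now use the following case of the theorem of Borel and Tits \cite[Th\'eor\`eme~(A)]{BoT}. Let $K$ and $L$ be infinite fields. Every homomorphism $\SL_n(K)\to\PGL_2(L)$ with Zariski dense image is the composite of the map induced by a field embedding $\sigma\colon K\to L$ and an $L$-isogeny $\SL_n\to\PGL_2$ with non-zero differential. Such an isogeny exists only for $n=2$, and then it is the quotient map followed by conjugation by an element of $\PGL_2(L)$.

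\begin{corollary}
\label{embedding}
We have $n=2$. For a suitable choice of $p$ in Proposition~\ref{projection}, there is a field embedding $\sigma\colon K\to L$ with $\vartheta(g)=\sigma(g)Z$ for all $g\in\SL_2(K)$.
\end{corollary}

\begin{proof}
By (iii), the image of $\SL_n(R)$ in $\PGL_2(L)$ under $\vartheta$ is not amenable. Proper algebraic subgroups of $\PGL_2$ are virtually solvable, so the image of $\SL_n(K)$ is Zariski dense, and the theorem applies. Replacing $p$ by a translate conjugates $\vartheta$. So we can arrange that $\vartheta(g)$ and $\sigma(g)$ agree in $\PGL_2(L)$ for $g\in\SL_2(K)$. They then differ by a homomorphism $\SL_2(K)\to L^\times/Z$, which is trivial because $\SL_2(K)$ is perfect.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Morita equivalent separable C*-algebras are stably isomorphic \cite{BGR}. By Lemma~\ref{quotient}, we obtain a decomposition \eqref{second} after replacing $D$ by $D\otimes\cK$. Now apply Corollary~\ref{embedding}.
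\end{proof}

\section{The embedding of function fields is onto}
\label{onto}

In this section and the next, $K$ and $L$ are function fields and $n=2$. Let $S_L$, $V_L$, $X_L$, $A_L$ and $M_L$ be the objects of Section~\ref{pre} for the ring $\Mat_2(R_L)$. We assume that \eqref{second} comes from an isomorphism $A\cong A_L$, so that
\[
 D=C_0(X_L)\rtimes V_L .
\]
We fix $p$ and $\sigma$ as in Corollary~\ref{embedding}, and regard $L$ as a finite extension of $K$ by means of $\sigma$. Our aim is the following.

\begin{proposition}
\label{surjective}
The isomorphism $A\cong A_L$ extends to an isomorphism $M\cong M_L$, and $K=L$.
\end{proposition}

We begin by constructing the second deformation. Put $L_\infty=\prod_{\fp\in S_L}L_\fp$ and
\[
 Y=X_L\times\widehat{\Mat_2(L_\infty)} .
\]
This group acts continuously on $D$ by
\[
 \alpha_{(x,\chi)}(fv_L^b)=\chi(b)\,f(\cdot-x)\,v_L^b\qquad(f\in C_0(X_L),\ b\in V_L).
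\]
The group $H$ acts on $Y$ by $h(x,\chi)=(hx,\chi\circ h^{-1})$, and $\beta_h\alpha_y=\alpha_{hy}\beta_h$. By local self-duality, $Y$ is a restricted product of the groups $\Mat_2(L_\fp)$ over all places $\fp$ of $L$. The matrix $h$ acts on each factor by left multiplication with $h$ or with its inverse transpose. So the balls around $0$ in the factor at $\fp$ are invariant under $H\cap\GL_2(O_\fp)$.

For $y\in Y$, let $j_y\colon A\to\hN$ be the regular representation given by
\[
 j_y(d)=\sum_{h\in H}\alpha_y\beta_h^{-1}(d)\otimes\epsilon_h,\qquad j_y(u_h)=1\otimes\lambda(h).
\]
Then $j_0=j$ and $\gamma_h\circ j_y=j_{hy}$, and $y\mapsto j_y(a)$ is strongly continuous for each $a\in A$. With $\Theta$ as in \eqref{Theta}, let $\omega$ be the normal state $\varphi\circ\Theta$ on $\hN$. It is supported under $e\in M$.

\begin{lemma}
\label{sequence}
Let $\Omega$ be arbitrary and let $\Gamma\subseteq\SL_2(K)$ be a subgroup. Let $(Y_k)$ be a decreasing sequence of $\Gamma$-invariant compact subgroups of $Y$ with trivial intersection, and put $F_k(a)=\int_{Y_k}j_y(a)\,dy$, using Haar probability measure. Then there is a $\Gamma$-central sequence $(\xi_k)$ such that
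\[
 \spkl{a\xi_k,\xi_k}=\omega(F_k(a))\quad(a\in A),\qquad\spkl{a\xi_k,\xi_ka}=\omega(a^*F_k(a))\quad(a\in A_\Gamma).
\]
\end{lemma}

\begin{proof}
Let $Q\subseteq\hN$ be the fixed point algebra of $\Gamma\subseteq H$ under $\gamma$. It contains $N$ and the range of each $F_k$. We claim that $A_\Gamma$ lies in the centralizer of $\omega|_Q$. Let $g\in\Gamma$, $a\in eBt_ge$ and $c\in Q$. By Proposition~\ref{projection} and Corollary~\ref{embedding}, we have $pa=a\gamma_g(p)$ and $ap=\gamma_g^{-1}(p)a$. Hence
\[
 \Theta(ac)=\frac1{\abs Z}\,a\sum_{h\in H}\gamma_h\bigl(\gamma_g(p)cp\bigr),\qquad
 \Theta(ca)=\frac1{\abs Z}\sum_{h\in H}\gamma_h\bigl(pc\gamma_g^{-1}(p)\bigr)\,a .
\]
Both sums converge strongly to elements of $M$. They are equal, because $\gamma_g(pc\gamma_g^{-1}(p))=\gamma_g(p)cp$. As $a$ lies in the centralizer of $\varphi$, the claim follows. So the positive vector $\xi\in L^2(Q)$ representing $\omega|_Q$ satisfies $\xi=e\xi e$ and $j(a)\xi=a\xi=\xi a$ for $a\in A_\Gamma$.

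Regard $F_k$ as a completely positive map into the operators on the right $M$-module $L^2(Q)z$. Its minimal Stinespring dilation $\cH_k=A\otimes_{F_k}L^2(Q)z$ is a bimodule. Let $\xi_k$ be the image of $\xi$ under the Stinespring isometry, which is right $M$-linear. The two formulas in the lemma are immediate. Since $F_k(a)\to j(a)$ strongly for all $a\in A$, we obtain for $a\in A_\Gamma$
\[
 \norm{a\xi_k-\xi_ka}^2=\omega(F_k(a^*a))-2\operatorname{Re}\omega(a^*F_k(a))+\omega(a^*a)\to0 .
\]
Finally $\xi_ke=\xi_k$, so the case $a=e$ gives $\norm{e\xi_ke-\xi_k}\to0$.
\end{proof}

For a closed $H$-invariant subgroup $Y'\subseteq Y$, let $\cF(Y')$ be the set of bounded functionals $\psi$ on $D$ for which $y\mapsto\psi\circ\alpha_y$ is norm continuous on $Y'$. It is a norm closed, $\beta$-invariant $D$-subbimodule of $D^*$.

\begin{lemma}
\label{continuous}
Every normal functional on $\oD$ restricts to an element of $\cF(Y)$.
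\end{lemma}

\begin{proof}
Let $w$ be a finite place of $K$, let $\Omega$ be adapted to $w$, and put $\Gamma=\SL_2(\cO(w))$. Let $Y^w\subseteq Y$ consist of the elements whose components above $w$ vanish. At all other places of $L$ the group $\Gamma$ is integral. Taking products of balls, we find a decreasing sequence of $\Gamma$-invariant compact open subgroups $Y_k\subseteq Y^w$ with trivial intersection. By Lemmas~\ref{sequence} and \ref{stable}, $\omega\circ F_k\to\varphi$ in norm on $A$. On $D$ we have
\[
 \omega(F_k(d))=\sum_{h\in H}\int_{Y_k}\omega\bigl(\alpha_y\beta_h^{-1}(d)\otimes\epsilon_h\bigr)\,dy .
\]
This is a norm convergent sum of positive functionals, and the $h$-th summand is invariant under the open subgroup $hY_k$ of $Y^w$. Hence $\varphi|_D\in\cF(Y^w)$.

By \cite[Theorem~III.2.7]{Ta}, $\cF(Y^w)=z_wD^*$ for a central projection $z_w\in D^{**}$, and $z_w$ is $\beta$-invariant. Its image in $\oD$ commutes with $D$ and with the $u_h$, so it is central in $M$. It is non-zero because $\varphi|_D\in\cF(Y^w)$, and so it is $1$. Thus all normal functionals on $\oD$ restrict to elements of $\cF(Y^w)$.

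Now apply this to two different places $w_1$ and $w_2$. The lemma follows, because $Y$ is the direct product of $Y^{w_1}$ and a closed subgroup of $Y^{w_2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{surjective}]
Put $\oD_L=L^\infty(X_L)\rtimes V_L$. The action $\alpha$ extends continuously to $\oD_L$. We first show that every $\psi\in\cF(Y)$ extends to a normal functional on $\oD_L$. Let $\Omega_f\subseteq X_L$ and $\Omega_\infty\subseteq\Mat_2(L_\infty)$ be compact open subgroups. The groups $\Omega_f\times\Omega_\infty^\perp$ form a neighbourhood basis of $0$ in $Y$. By norm approximation we may assume that $\psi$ is invariant under one of them. Then $\psi$ factors through the average over this group. The average is normal on $\oD_L$ and maps $D$ onto
\[
 C_0(X_L/\Omega_f)\rtimes(V_L\cap\Omega_\infty).
\]
Here the space $X_L/\Omega_f$ is discrete. The stabilizers are finite, because $V_L$ is discrete in $X_L\times\Mat_2(L_\infty)$. So this crossed product is a direct sum of algebras of compact operators, and its functionals are normal in every faithful representation. Hence $\psi$ is normal on $\oD_L$.

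Together with Lemma~\ref{continuous}, this shows that the identity of $D$ extends to a normal surjection $\oD_L\to\oD$. By Corollary~\ref{unique} for $L$, the algebra $\oD_L$ is an irreducible subfactor of $M_L$. Therefore $\oD\cong\oD_L$, the action $\beta$ on this factor is outer, and $N\cong M_L$ is a factor. In particular $z=1$ and $M=N\cong M_L$.

Next we claim that $N'\cap\hN=\Cz1$. If $c=(c_{h,k})\in\hN$ commutes with $j(D)$, then $\beta_h^{-1}(d)c_{h,k}=c_{h,k}\beta_k^{-1}(d)$ for all $d\in\oD$. By outerness, $c\in1\otimes\ell^\infty(H)$. If $c$ also commutes with $1\otimes\lambda(H)$, it is scalar.

By Proposition~\ref{projection}, the projection $\sum_{h\in\vartheta(G)}\gamma_h(p)$ commutes with $B$ and with all $t_g$, hence with $M=N$. So it is $1$, which means that $\vartheta$ is onto. Passing to commutator subgroups, we find $\SL_2(L)\subseteq\SL_2(K)Z$. For $c\in L$, the matrix $\left(\begin{smallmatrix}1&c\\0&1\end{smallmatrix}\right)$ is therefore a scalar multiple of a matrix over $K$. Thus $c\in K$.
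\end{proof}

\section{The C*-algebra determines the infinite places}
\label{places}

We keep the assumptions of Section~\ref{onto}. We now know that $K=L$, so $S$ and $S_L$ are sets of places of the same field.

\begin{proposition}
\label{infinite}
We have $S\subseteq S_L$.
\end{proposition}

The idea is that an infinite and a finite place together produce a rigid group of Heisenberg type. If both places were finite for $R_L$, this group would lie in the centralizer of a normal state on a von Neumann algebra of type I.

\begin{proof}
Suppose that $w_0\in S\setminus S_L$, and choose $w\notin S\cup S_L$. We use the standard subgroup $\Omega$ and put
\[
 R_0=\cO(w_0)\subseteq R,\qquad\Gamma=\SL_2(\cO(w_0,w)),\qquad W=W(\{w\},R_0).
\]
The group $\Gamma$ is integral at all places in $S_L$. So $\Mat_2(L_\infty)$ is an increasing union of $\Gamma$-invariant compact open subgroups $\Omega_{\infty,k}$. Apply Lemma~\ref{sequence} to $Y_k=\{0\}\times\Omega_{\infty,k}^\perp$. By Proposition~\ref{uniform}, we can fix $k$ such that
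\begin{equation}
\label{half}
 \operatorname{Re}\omega(a^*F_k(a))\geq\tfrac12\qquad\text{for all }a\in W .
\end{equation}

By Fourier transform on $Y_k$,
\[
 D\rtimes_\alpha Y_k\cong C_0\bigl(X_L\times\Mat_2(L_\infty)/\Omega_{\infty,k}\bigr)\rtimes V_L .
\]
The action on the right is proper, since $V_L$ is discrete in $X_L\times\Mat_2(L_\infty)$ and $\Omega_{\infty,k}$ is compact. So this C*-algebra is of type I. We represent its tensor product with $\cK(\ell^2(H))$ on $\cH=L^2(Y_k,L^2(\hN))$, letting $Y_k$ act by translation and $c\in D\otimes\cK(\ell^2(H))$ by $(c\eta)(y)=(\alpha_y\otimes\id)(c)\eta(y)$. The weak closure $\cT$ of the image is of type I and commutes with the right action of $\hN$. For $a\in A$, the element $j(a)$ is a multiplier of $D\otimes\cK(\ell^2(H))$. So $(a\eta)(y)=j_y(a)\eta(y)$ defines a representation $A\to\cT$.

Let $\xi_\omega\in L^2(\hN)$ be the positive vector representing $\omega$. As $W$ commutes with $p$, it lies in the centralizer of $\omega$, so it commutes with $\xi_\omega$. For the constant function $\eta_0\in\cH$ with value $\xi_\omega$, we therefore have
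\[
 \spkl{a\eta_0a^*,\eta_0}=\omega(a^*F_k(a))\qquad(a\in W).
\]
By \eqref{half}, the element $\eta$ of least norm in the closed convex hull of the vectors $a\eta_0a^*$ is non-zero. It lies in $e\cH e$ and commutes with $W$. So $\eta$ defines a non-zero positive normal functional on $e\cT e$ which is invariant under conjugation by $W$.

Consider the density of this functional with respect to a faithful normal semifinite trace. It has a non-zero spectral projection $f$ of finite trace, and $f$ commutes with $W$. The algebra $f\cT f$ is finite of type I, so it has a unital finite-dimensional representation. Hence the subalgebra $C^*(W)\subseteq eAe$ has one as well. The spectrum of $C(\Omega_w)$ in this representation is a finite non-empty subset of $\Omega_w$, and it is invariant under translation by the infinite group $\Mat_2(R_0)$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
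Clearly (c) implies (a). A Morita equivalence matches the largest proper ideals and passes to the quotients, so (a) implies (b) by Lemma~\ref{quotient}.

Assume (b), and let $A$ and $A_L$ be the crossed products attached to $\Mat_n(R_K)$ and $\Mat_2(R_L)$. By Lemma~\ref{quotient} and \cite{BGR}, $A\cong A_L$. For $n=1$ the algebra $A$ would be nuclear, whereas $A_L$ is not. So $n\geq2$. By Theorem~\ref{main2}, $n=2$ and $K$ embeds into $L$. The situation is now symmetric, so $L$ also embeds into $K$. For number fields, comparing degrees gives $K\cong L$ and hence $R_K\cong R_L$.

For function fields, Propositions~\ref{surjective} and \ref{infinite} give an isomorphism $\sigma\colon K\to L$ which maps $S$ into $S_L$. By symmetry, $\abs{S_L}\leq\abs S$. So $\sigma$ maps $S$ onto $S_L$, and $\sigma(R_K)=R_L$.
\end{proof}

\begin{remark}
The proof of Lemma~\ref{quotient} applies to every non-zero quotient of $eA_{\max}e$. So Theorem~\ref{main1} remains true if the ring C*-algebras in (a) are replaced by any completions between the full and the reduced one.
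\end{remark}

\begin{remark}
The size of the matrices enters in two ways. The rigidity in Section~\ref{rigid} requires $n\geq2$, and for $n=1$ the ring cannot be recovered \cite{LL,Li2}. The deformation in Lemma~\ref{height} does not exist for $\GL_m(L)$ with $m\geq3$, since these groups contain infinite subgroups with property (T). Our method therefore does not compare two matrix rings which both have size at least $3$, and we do not know whether $\fA[\Mat_3(R)]$ determines $R$.
\end{remark}

\begin{thebibliography}{GHW}
\setlength{\parskip}{0pt}

\bibitem[AS]{AS} R.~J. Archbold and J.~S. Spielberg, \emph{Topologically free actions and ideals in discrete C*-dynamical systems}, Proc. Edinburgh Math. Soc. \textbf{37} (1994), 119--124.

\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem[BoT]{BoT} A. Borel and J. Tits, \emph{Homomorphismes ``abstraits'' de groupes alg\'ebriques simples}, Ann. of Math. \textbf{97} (1973), 499--571.

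\bibitem[BGR]{BGR} L.~G. Brown, P. Green and M.~A. Rieffel, \emph{Stable isomorphism and strong Morita equivalence of C*-algebras}, Pacific J. Math. \textbf{71} (1977), 349--363.

\bibitem[BL1]{BL1} C. Bruce and X. Li, \emph{Algebraic actions I. C*-algebras and groupoids}, arXiv:2209.05823.

\bibitem[BL2]{BL2} C. Bruce and X. Li, \emph{Algebraic actions II. Groupoid rigidity}, arXiv:2301.04459.

\bibitem[BrT]{BrT} C. Bruce and T. Takeishi, \emph{Constructing number field isomorphisms from *-isomorphisms of certain crossed product C*-algebras}, arXiv:2203.08690.

\bibitem[Bu]{Bu} M. Burger, \emph{Kazhdan constants for $\SL(3,\Zz)$}, J. Reine Angew. Math. \textbf{413} (1991), 36--67.

\bibitem[CHH]{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988), 97--110.

\bibitem[Cu]{Cu} J. Cuntz, \emph{C*-algebras associated with the $ax+b$-semigroup over $\mathbb N$}, in: K-theory and Noncommutative Geometry, European Mathematical Society, 2008, 201--215.

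\bibitem[CL1]{CL1} J. Cuntz and X. Li, \emph{The regular C*-algebra of an integral domain}, arXiv:0807.1407.

\bibitem[CL2]{CL2} J. Cuntz and X. Li, \emph{C*-algebras associated with integral domains and crossed products by actions on adele spaces}, J. Noncommut. Geom. \textbf{5} (2011), 1--37.

\bibitem[CL3]{CL3} J. Cuntz and X. Li, \emph{K-theory for ring C*-algebras attached to polynomial rings over finite fields}, J. Noncommut. Geom. \textbf{5} (2011), 331--349.

\bibitem[Di]{Di} J. Dixmier, \emph{C*-algebras}, North-Holland, 1977.

\bibitem[FH]{FH} J. Faraut and K. Harzallah, \emph{Distances hilbertiennes invariantes sur un espace homog\`ene}, Ann. Inst. Fourier \textbf{24} (1974), no.~3, 171--217.

\bibitem[GHW]{GHW} E. Guentner, N. Higson and S. Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. IH\'ES \textbf{101} (2005), 243--268.

\bibitem[Io]{Io} A. Ioana, \emph{Relative property (T) for the subequivalence relations induced by the action of $\SL_2(\Zz)$ on $\Tz^2$}, Adv. Math. \textbf{224} (2010), 1589--1617.

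\bibitem[IS]{IS} A. Ioana and Y. Shalom, \emph{Rigidity for equivalence relations on homogeneous spaces}, Groups Geom. Dyn. \textbf{7} (2013), 403--417.

\bibitem[KT]{KT} Y. Kubota and T. Takeishi, \emph{Reconstructing the Bost--Connes semigroup actions from K-theory}, arXiv:1709.03281.

\bibitem[Li1]{Li1} X. Li, \emph{Ring C*-algebras}, Math. Ann. \textbf{348} (2010), 859--898.

\bibitem[Li2]{Li2} X. Li, \emph{K-theory for ring C*-algebras attached to function fields with only one infinite place}, arXiv preprint, April 2011.

\bibitem[LL]{LL} X. Li and W. L\"uck, \emph{K-theory for ring C*-algebras: the case of number fields with higher roots of unity}, J. Topol. Anal. \textbf{4} (2012), 449--479.

\bibitem[Po]{Po} S. Popa, \emph{On a class of type II$_1$ factors with Betti numbers invariants}, Ann. of Math. \textbf{163} (2006), 809--899.

\bibitem[Sh]{Sh} Y. Shalom, \emph{Bounded generation and Kazhdan's property (T)}, Publ. Math. IH\'ES \textbf{90} (1999), 145--168.

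\bibitem[Su]{Su} Y. Suzuki, \emph{Haagerup property for C*-algebras and rigidity of C*-algebras with property (T)}, arXiv:1212.5030.

\bibitem[Ta]{Ta} M. Takesaki, \emph{Theory of Operator Algebras I--III}, Springer, 2002--2003.

\bibitem[We]{We} A. Weil, \emph{Basic Number Theory}, Springer, 1995.

\end{thebibliography}

\end{document}
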